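\documentclass[11pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{thma}{Theorem}[section]
\newtheorem{lemma}[thma]{Lemma}
\newtheorem{prop}[thma]{Proposition}
\newtheorem{cor}[thma]{Corollary}
\newtheorem{defi}[thma]{Definition}
\newtheorem{remark}{Remark}
\newtheorem*{thma*}{Theorem}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{The six-vertex model is rough at every non-zero slope}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The six-vertex model is expected to have the same three phases as periodic dimer models (frozen, rough and smooth), with the flat antiferroelectric state as its only smooth phase. We prove that its tilted states are rough. Consider any weights with $\Delta\le 1/2$, a range which contains square ice and the whole antiferroelectric regime, and any slope which is neither zero nor frozen. We show that the height difference between two faces at distance $n$ around a cylinder has variance at least a constant times $\log n$, uniformly in the circumference. It follows that the correlations in the full-plane limit are not summable. The proof is of Mermin--Wagner type, with the Yang--Baxter equation taking the place of a continuous symmetry.
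\end{abstract}

\section{Introduction}

A random surface with fixed boundary values can split into macroscopic regions of three kinds. In a \emph{frozen} region the configuration is deterministic. In a \emph{smooth} region the heights have bounded fluctuations and correlations decay exponentially. In a \emph{rough} region the fluctuations are unbounded and correlations decay polynomially. For periodic dimer models, Kenyon, Okounkov and Sheffield~\cite{KOS} showed that the phase is determined by the slope of the surface. Only finitely many slopes are smooth, and all other non-frozen slopes have logarithmic variance. The simplest example with all three phases is the two-periodic Aztec diamond~\cite{CJ}. The geometry of its rough-smooth interface was studied by Beffara, Chhita and Johansson~\cite{BCJ}, and Chhita, Dauvergne and Finn~\cite{CDF} have since identified the Airy line ensemble there.

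It is pointed out in~\cite{BCJ} that the same picture should hold for the six-vertex model, where there are no determinantal formulas. In the antiferroelectric regime, simulations~\cite{AR} show a flat smooth region surrounded by a tilted region, much as in the two-periodic Aztec diamond; see~\cite{GoLi} for the expected phases and~\cite{Buf,BO} for recent progress on limit shapes. The Bethe ansatz predicts that the tilted phase is rough for every slope and at every temperature~\cite{SYY,Nol}. The question we address is whether this is true. In other words, does the six-vertex model have a rough side to its rough-smooth interface, or can a tilted surface lock into the lattice and form another smooth phase?

At zero slope the answer is well understood in terms of the parameter $\Delta$ defined below. The model is smooth for $\Delta<-1$~\cite{DGHMT,GP}. For the isotropic model with $-1\le\Delta\le 1/2$ it is rough with logarithmic variance~\cite{CPST,DHLRR,DKMO}; see also~\cite{GlLa}, and~\cite{DKLM,OAI} for convergence to the Gaussian free field. These proofs rely on reflection symmetries of the flat state, which a tilt destroys.

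Much less is known at non-zero slope. Sheffield~\cite{She} proved, for nearest-neighbor convex potentials, that irrational slopes are rough. His argument gives no rate and says nothing about rational slopes, which are the ones that could lock. Giuliani, Mastropietro and Toninelli~\cite{GMT} obtained the Gaussian free field at non-zero slopes for small perturbations of the dimer model, which for the six-vertex model means $\Delta$ close to $0$. For solid-on-solid models, tilted surfaces are known to be rough at high temperature~\cite{LO,OS}, and at low temperature in the presence of a potential which makes them close to lozenge tilings~\cite{LL}. We know of no earlier result which covers all non-zero slopes of the six-vertex model away from $\Delta=0$, or which shows that a rational non-zero slope is rough in the antiferroelectric regime.

In this paper, we prove a logarithmic lower bound on the variance at every non-zero non-frozen slope, for all weights with $\Delta\le1/2$. The Bethe ansatz is not used. The rest of this introduction defines the model and its tilted measures, and gives an informal version of the main theorem.

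\subsection{The six-vertex model}
We work with the height function on a cylinder. Fix integers $L\ge3$ and $m$ with $|m|<L$ and $m\equiv L \pmod 2$. We call the points of $\Z^2$ \emph{faces}. A \emph{height function} is a map $h:\Z^2\to\Z$ such that $h(x,y)\equiv x+y\pmod2$, the values at nearest neighbors differ by one, and
\[
h(x+L,y)=h(x,y)+m .
\]
Only height differences will matter. We regard $x$ as an element of $\Z_L=\Z/L\Z$, and write $|x|$ for its distance to $0$ in $\Z_L$. The faces $(\cdot,y)$ form \emph{line} $y$.

The \emph{vertex} $(x,y)$ is the unit square with lower left corner $(x,y)$, and the vertices $(\cdot,y)$ form \emph{row} $y$, which lies between lines $y$ and $y+1$. Given $a,b,c>0$, the weight of a vertex is
\begin{equation}\label{eq:weights}
w(x,y)=\begin{cases}
a&\text{if } h(x,y)\ne h(x+1,y+1),\\
b&\text{if } h(x+1,y)\ne h(x,y+1),\\
c&\text{otherwise.}
\end{cases}
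\end{equation}
The first two cases exclude each other. We speak of vertices of type $a$, $b$ and $c$, and we set
\[
\Delta=\frac{a^2+b^2-c^2}{2ab}.
\]
The antiferroelectric regime is $\Delta<-1$, the free-fermion case is $\Delta=0$, and square ice, $a=b=c$, has $\Delta=1/2$.

\subsection{Tilted measures}
The horizontal slope is $\rho_1=m/L$. The vertical slope is produced by a field $H\in\mathbb R$. Give row $y$ the weight
\[
\mathtt w_y=\prod_{x\in\Z_L}w(x,y)\,e^{H(h(x,y+1)-h(x,y))}.
\]
Let $\sigma_y=(h(x+1,y)-h(x,y))_{x\in\Z_L}$ be the increments along line $y$. This is a sequence of $L$ signs with sum $m$. The \emph{transfer matrix} $T(\sigma,\sigma')$ is the sum of $\mathtt w_0$ over the configurations on lines $0$ and $1$, up to an additive constant, with $\sigma_0=\sigma$ and $\sigma_1=\sigma'$.

The entry $T(\sigma,\sigma')$ is positive when $\sigma'=\sigma$, and when $\sigma'$ is obtained from $\sigma$ by exchanging two neighboring signs. Hence the Perron--Frobenius theorem gives a simple largest eigenvalue $\lambda$, with positive left and right eigenvectors $\ell$ and $r$, which we normalize by $\ell\cdot r=1$. The \emph{six-vertex measure on the infinite cylinder} gives a configuration on lines $y_0,\dots,y_1$ the probability
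\begin{equation}\label{eq:measure}
\ell(\sigma_{y_0})\,r(\sigma_{y_1})\prod_{y=y_0}^{y_1-1}\frac{\mathtt w_y}{\lambda}.
\end{equation}
It is the limit of the measures on finite cylinders with free ends, and it is invariant under translations in both directions. Its vertical slope is $\rho_2=\E[h(0,1)-h(0,0)]$.

By Lemma~\ref{lem:field} below, each $\rho_2\in(-1,1)$ is obtained from exactly one $H$. We write $\P_{L,\rho}$ for the measure with slope $\rho=(\rho_1,\rho_2)$. The slopes on the boundary of $[-1,1]^2$ are the frozen ones.

\subsection{Informal Statement of Theorem}

\begin{thma*}[Informal version of Theorem~\ref{thm:main}]
Assume that $\Delta\le1/2$. If $\rho$ is neither zero nor frozen, then under $\P_{L,\rho}$ the variance of $h(n,0)-h(0,0)$ is at least a constant times $\log n$, uniformly in $L$.
\end{thma*}

\begin{remark}
\begin{enumerate}
\item The assumption $\rho\neq0$ cannot be dropped, since the flat state is smooth when $\Delta<-1$. The theorem says that an arbitrarily small tilt makes it rough, however large $c$ is.
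\item The weights need not satisfy the condition $c\ge\max(a,b)$ for the FKG inequality. The restriction $\Delta\le1/2$ is needed only for one concentration estimate, Proposition~\ref{prop:conc}.
\item We do not prove a matching upper bound. The theorem also concerns the translation-invariant states, and not the tilted region of a given finite domain.
\end{enumerate}
\end{remark}

The idea of the proof is as follows. Weights with the same $\Delta$ form a curve, and the law of the heights on one line is constant along this curve~\cite{Bax}. The vertical slope, however, is not constant: it moves from $-\rho_1$ to $\rho_1$ and passes through $\rho_2$. At some point of the curve it therefore has a non-zero derivative. At that point, exchanging two rows with infinitesimally different weights preserves the measure and shifts the heights between them by a non-zero amount on average. This acts like a continuous symmetry of the integer-valued heights, and we apply the Mermin--Wagner argument to it.

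The infinitesimal form of the Yang--Baxter equation that we use is due to Sutherland~\cite{Sut}. Irreversible dynamics which preserve six-vertex measures, and which are close relatives of this identity, were constructed in~\cite{BB,NP}. Exchanges of rows have been used to transport estimates between models in~\cite{DLM}. The Cauchy--Schwarz step is Bogoliubov's inequality, as used in~\cite{MW,Mer}. The martingale and log-concavity arguments in Section~\ref{sec:conc} follow~\cite{CEP} and~\cite{She}.

\section{Combinatorial definitions}\label{sec:comb}

In this section, we parametrize the weights with a given $\Delta$, state Sutherland's identity for height functions, and use it to define the random field on which the proof is based.

From now on we assume that $\Delta\le1/2$, and we normalize $c=1$. The pairs $(a,b)\in[0,\infty)^2$ with
\begin{equation}\label{eq:curve}
a^2+b^2-2\Delta ab=1
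\end{equation}
form a compact arc from $(0,1)$ to $(1,0)$, on which $a,b\le2$. We parametrize the arc by $\theta\in[0,\theta_*]$ through
\begin{equation}\label{eq:ode}
\dot a=b-\Delta a,\qquad \dot b=\Delta b-a,\qquad (a(0),b(0))=(0,1),
\end{equation}
where the dot denotes $d/d\theta$. This vector field is tangent to the arc and satisfies $\dot ab-a\dot b=1$. Hence it runs through the whole arc in a finite time $\theta_*$, which depends only on $\Delta$.

With $L$, $m$ and $H$ held fixed, write $T_\theta$, $\lambda_\theta$ and $\P_\theta$ for the transfer matrix, its largest eigenvalue and the measure \eqref{eq:measure} at $\theta\in(0,\theta_*)$. The vertical slope now depends on $\theta$, and we denote it by
\[
J(\theta)=\E_\theta[h(0,1)-h(0,0)].
\]
We also set
\[
\eps(x,y)=\frac{d}{d\theta}\log w(x,y),\qquad \mathtt E_y=\sum_{x\in\Z_L}\eps(x,y).
\]
Thus $\eps(x,y)$ equals $\dot a/a$, $\dot b/b$ or $0$, according to the type of the vertex.

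Fix $y$, and write $B_x=h(x,y-1)$, $M_x=h(x,y)$ and $U_x=h(x,y+1)$ for the lower, middle and upper lines. Suppose that $B$ and $U$ are given. Let $S_x$ be the set of integers at distance one from both $B_x$ and $U_x$. We say that $x$ is \emph{free} if $B_x=U_x$, in which case $S_x$ has two elements. Otherwise $S_x$ has one element.

Define two matrices indexed by $(M_x,M_{x+1})\in S_x\times S_{x+1}$ by
\[
W_x=w(x,y-1)\,w(x,y),\qquad W'_x=w(x,y-1)\,w(x,y)\big(\eps(x,y)-\eps(x,y-1)\big)
\]
if $|M_x-M_{x+1}|=1$, and by $W_x=W_x'=0$ otherwise. The field contributes $e^{H(U_x-B_x)}$ to the two rows, which does not involve $M$. So, given all the other lines, the law of $M$ is proportional to $\prod_xW_x(M_x,M_{x+1})$. Finally, define a matrix indexed by $S_x\times S_x$ by
\[
Q_x=\begin{pmatrix}-\Delta&1\\1&-\Delta\end{pmatrix}\ \text{ if $x$ is free},\qquad Q_x=0\ \text{ otherwise}.
\]

\begin{lemma}[Sutherland's identity]\label{lem:suth}
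For all $B$, $U$ and $x$, we have $W'_x=Q_xW_x-W_xQ_{x+1}$.
\end{lemma}

The off-diagonal entries of $Q_x$ assign two different heights to the same face, so $Q_x$ is not a random variable. We replace it by one which has the same effect, at the price of looking a random distance to the left. Let $\beta_x=B_{x+1}-B_x$ and
\begin{equation}\label{eq:k}
k(x,y)=\min\{k\ge2:\ \beta_{x-k}\ne\beta_{x-1}\}.
\end{equation}
This is a function of line $y-1$ only. Whenever we use it, we will have $|\rho_1|\le1-\eta$ and $L\ge6/\eta$ for some $\eta>0$. Each sign then occurs at least three times among the $\beta_x$, so that $k(x,y)\le L-2$.

\begin{lemma}\label{lem:ratio}
Let $k=k(x,y)$ and $p=x-k$. For each $M_p\in S_p$, the row vector
\begin{equation}\label{eq:u}
u=\delta_{M_p}W_pW_{p+1}\cdots W_{x-1},
\end{equation}
indexed by $S_x$, has strictly positive entries. The ratio of any two of its entries is at most $Ck$, where $C$ depends only on a positive lower bound for $a$ and $b$.
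\end{lemma}

Lemmas~\ref{lem:suth} and~\ref{lem:ratio} are proved in Appendix~\ref{app} by writing out the matrices.

\begin{defi}\label{def:phi}
With $u$ as in \eqref{eq:u} and $M$ the actual heights on line $y$, let
\[
q(x,y)=\frac{(uQ_x)(M_x)}{u(M_x)}
\]
and
\[
\varphi(x,y)=\eps(x,y)-\eps(x,y-1)+q(x+1,y)-q(x,y).
\]
\end{defi}

The field $\varphi$ is the discrete divergence of $(q,\eps)$. In particular,
\begin{equation}\label{eq:telescope}
\sum_{x\in\Z_L}\varphi(x,y)=\mathtt E_y-\mathtt E_{y-1}.
\end{equation}
Since $k(x+1,y)\le k(x,y)+1$, the variable $\varphi(x,y)$ is determined by the height differences on lines $y-1,y,y+1$ in columns $x-k(x,y),\dots,x+1$. By Lemma~\ref{lem:ratio},
\begin{equation}\label{eq:phibound}
|\varphi(x,y)|\le C\,k(x,y),
\end{equation}
where $C$ depends only on $\Delta$ and on a positive lower bound for $a$ and $b$.

\section{Main Theorem}

Write $X_n=h(n,0)-h(0,0)$. We can now state the main theorem.

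\begin{thma}\label{thm:main}
Let $a,b,c>0$ satisfy $\Delta\le1/2$, and let $\eta>0$. There are constants $c_0,C,n_0>0$, depending only on $a,b,c$ and $\eta$, with the following property. If
\[
\eta\le\max(|\rho_1|,|\rho_2|)\le1-\eta\qquad\text{and}\qquad n_0\le n\le L/2,
\]
then
\begin{equation}\label{eq:main}
\Var_{L,\rho}(X_n)\ge c_0\log n\qquad\text{and}\qquad \max_{j}\P_{L,\rho}[X_n=j]\le\frac{C}{\sqrt{\log n}}.
\end{equation}
\end{thma}

To pass to the plane, let $\rho\in(-1,1)^2$, and let $\mu$ be any subsequential local limit of $\P_{L,\rho^{(L)}}$ as $L\to\infty$ with $\rho^{(L)}\to\rho$. Then $\mu$ is a translation-invariant Gibbs measure for the six-vertex model with mean slope $\rho$. Write $\nabla_ih(z)=h(z+e_i)-h(z)$, where $e_1=(1,0)$ and $e_2=(0,1)$.

\begin{cor}\label{cor:plane}
Assume that $\Delta\le1/2$ and $\rho\ne0$. Then \eqref{eq:main} holds under $\mu$ for all $n\ge n_0$. Moreover,
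\begin{equation}\label{eq:nonsum}
\sum_{i=1}^2\sum_{z\in\Z^2}\big|\Cov_\mu(\nabla_ih(0),\nabla_ih(z))\big|=\infty .
\end{equation}
\end{cor}

So $\mu$ is not smooth in any of the usual senses. The variance of the height differences is unbounded. There is no law on height functions with gradient $\mu$ under which the variables $h(z)-\rho\cdot z$ are tight. The correlations do not decay exponentially, nor even like $|z|^{-2-\delta}$ for some $\delta>0$. Both the order $\log n$ and the exponent $2$ are attained at $\Delta=0$~\cite{KOS}.

\begin{remark}
\begin{enumerate}
\item For square ice, Sheffield~\cite[Chapter 9]{She} proved that there is only one ergodic Gibbs measure of each slope in $(-1,1)^2$. The concentration argument in Section~\ref{sec:conc} applies also along a vertical segment when $a=b\le c$, so $\mu$ has slope $\rho$ almost surely. Hence, for square ice, Corollary~\ref{cor:plane} applies to every ergodic Gibbs measure with non-zero non-frozen slope. We make no claim about uniqueness for other weights.
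\item For $a=b$ and $H=0$, the law of $\sigma_0$ is that of the spins in the ground state of the XXZ chain with magnetization $\rho_1$~\cite{Bax}. Theorem~\ref{thm:main} then says that, for $\Delta\le1/2$ and $0<|\rho_1|<1$, the total spin in an interval of length $n$ has variance at least $c_0\log n$.
\end{enumerate}
\end{remark}

We expect that the variance is of order exactly $\log|z|$ in every direction $z$, that the height function converges to a Gaussian free field, and that this holds for all $\Delta<1$. None of these stronger statements is proved here.

The proof of Theorem~\ref{thm:main} has four ingredients. They are stated in Section~\ref{sec:aux} and combined in Section~\ref{sec:proof}. In Section~\ref{sec:curve} we prove the two which concern the dependence on $\theta$. Section~\ref{sec:conc} contains the concentration estimate, and Section~\ref{sec:bog} the Mermin--Wagner argument.

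\section{Auxiliary Results}\label{sec:aux}

Throughout this section $L$, $m$ and $H$ are fixed. No constant depends on $L$.

\subsection{Changing the weights}
The first ingredient is a form of the commutation of transfer matrices.

\begin{prop}\label{prop:commute}
The eigenvectors $\ell$ and $r$ can be chosen independently of $\theta\in(0,\theta_*)$. In particular, the law of $\sigma_0$ under $\P_\theta$ does not depend on $\theta$. Moreover, $J$ is differentiable and, with $s=h(0,0)-h(0,-1)$,
\begin{equation}\label{eq:Jprime}
\E_\theta\big[s\,(\mathtt E_0-\mathtt E_{-1})\big]=-J'(\theta).
\end{equation}
\end{prop}

\subsection{The vertical slope at the ends of the curve}
The second ingredient will show that $J$ is not constant.

\begin{prop}\label{prop:ends}
For all $\delta,H_0>0$ there is $\theta_0>0$, depending only on $\Delta$, $\delta$ and $H_0$, such that if $|H|\le H_0$ then
\[
|J(\theta)+\rho_1|\le\delta\ \text{ for }\theta\le\theta_0,\qquad |J(\theta)-\rho_1|\le\delta\ \text{ for }\theta\ge\theta_*-\theta_0 .
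\]
\end{prop}

The bound on $H$ comes from the following lemma.

\begin{lemma}\label{lem:field}
For fixed $a,b,c>0$, the map $H\mapsto\rho_2$ is a bijection from $\mathbb R$ to $(-1,1)$. It satisfies $|H|\le C/(1-|\rho_2|)$, where $C$ depends only on $a,b,c$.
\end{lemma}

These two propositions and the lemma are proved in Section~\ref{sec:curve}.

\subsection{Concentration on a line}

\begin{prop}\label{prop:conc}
For all $\theta\in(0,\theta_*)$, $1\le n<L$ and $t>0$,
\begin{equation}\label{eq:azuma}
\P_\theta\big[|X_n-\rho_1n|\ge t\big]\le2e^{-t^2/(2n)}.
\end{equation}
Moreover, there is an absolute constant $C$ such that
\begin{equation}\label{eq:anti}
\Var_\theta(X_n)\,\Big(\max_j\P_\theta[X_n=j]\Big)^2\le C .
\end{equation}
\end{prop}

The proof is given in Section~\ref{sec:conc}.

\subsection{A Bogoliubov inequality}
The last ingredient is the main one. It says that the heights must fluctuate if the vertical slope responds to a change of the weights.

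\begin{prop}\label{prop:bog}
Let $\eta,\theta_0>0$. Assume that $|\rho_1|\le1-\eta$, $L\ge6/\eta$ and $\theta\in[\theta_0,\theta_*-\theta_0]$. There are $C,c_1>0$, depending only on $\Delta$, $\eta$ and $\theta_0$, such that for $16\le n\le L/2$,
\begin{equation}\label{eq:bog}
|J'(\theta)|\le C\left(\frac{\Var_\theta(X_n)}{\log n}\right)^{1/2}+Ce^{-c_1\sqrt n}.
\end{equation}
\end{prop}

The proof is given in Section~\ref{sec:bog}.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\theta_1\in(0,\theta_*)$ be the parameter of the given weights, and let $H$ be the field which gives the vertical slope $\rho_2$. Thus $\P_{L,\rho}=\P_{\theta_1}$ and $J(\theta_1)=\rho_2$. By Lemma~\ref{lem:field}, $|H|\le H_0$ for some $H_0$ depending only on $a,b,c$ and $\eta$.

Apply Proposition~\ref{prop:ends} with $\delta=\eta/2$, and decrease $\theta_0$ if necessary so that $\theta_0<\theta_1<\theta_*-\theta_0$. We have
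\[
\max\big(|\rho_2+\rho_1|,\,|\rho_2-\rho_1|\big)=|\rho_1|+|\rho_2|\ge\eta .
\]
Hence $J(\theta_1)$ differs by at least $\eta/2$ from one of $J(\theta_0)$ and $J(\theta_*-\theta_0)$. By the mean value theorem, there is $\theta\in[\theta_0,\theta_*-\theta_0]$ with
\[
|J'(\theta)|\ge\frac{\eta}{2\theta_*}.
\]
This $\theta$ may depend on $L$ and $\rho$, but the constants in Proposition~\ref{prop:bog} do not.

Choose $n_0\ge\max(16,3/\eta)$ so large that the last term in \eqref{eq:bog} is at most $\eta/(4\theta_*)$ for $n\ge n_0$. Then $\Var_\theta(X_n)\ge c_0\log n$ for $n_0\le n\le L/2$. The variable $X_n$ is a function of $\sigma_0$, so by Proposition~\ref{prop:commute} it has the same law under $\P_\theta$ and $\P_{\theta_1}$. This proves the first inequality in \eqref{eq:main}. The second follows from \eqref{eq:anti}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:plane}]
For fixed $n$ the variable $X_n$ is bounded and local, so \eqref{eq:main} passes to the limit.

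Suppose that the sum in \eqref{eq:nonsum} is finite. Then the stationary fields $\nabla_1h$ and $\nabla_2h$ have continuous spectral densities $G_1(\xi)$ and $G_2(\xi)$, $\xi\in[-\pi,\pi]^2$. Put $d_j=|1-e^{\mathrm i\xi_j}|^2$ and $G=G_1+G_2$. Since $\nabla_2\nabla_1h=\nabla_1\nabla_2h$, we have $d_2G_1=d_1G_2$, and so $G_1=d_1G/(d_1+d_2)$. Also $G_1(0,\xi_2)=0$ for $\xi_2\neq0$ and $G_2(\xi_1,0)=0$ for $\xi_1\ne0$, so that $G(0)=0$ by continuity. Therefore
\[
\Var_\mu(X_n)=\int\frac{|1-e^{\mathrm in\xi_1}|^2\,G(\xi)}{d_1+d_2}\,\frac{d\xi}{(2\pi)^2}\le C\int\min(n^2|\xi|^2,1)\,\frac{G(\xi)}{|\xi|^2}\,d\xi=o(\log n).
\]
This contradicts \eqref{eq:main}.
\end{proof}

\section{Proofs of Proposition~\ref{prop:commute} and Proposition~\ref{prop:ends}}\label{sec:curve}

\begin{proof}[Proof of Proposition~\ref{prop:commute}]
An entry of $T_\theta\dot T_\theta-\dot T_\theta T_\theta$ is a sum over configurations on three lines. For fixed outer lines $B$ and $U$, the sum over the middle line equals
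\[
e^{H\sum_x(U_x-B_x)}\sum_{x=0}^{L-1}\operatorname{tr}\big(W_0\cdots W_{x-1}W'_xW_{x+1}\cdots W_{L-1}\big).
\]
By Lemma~\ref{lem:suth}, the sum over $x$ telescopes to zero. So $T_\theta$ commutes with $\dot T_\theta$.

The eigenvalue $\lambda_\theta$ is simple, so it is smooth in $\theta$, and we may choose $r=r_\theta$ smoothly. By the commutation, $\dot T_\theta r$ lies in the eigenspace of $\lambda_\theta$ and is therefore a multiple of $r$. The multiple is $\ell\dot T_\theta r=\dot\lambda_\theta$. Differentiating $T_\theta r=\lambda_\theta r$ now gives $(T_\theta-\lambda_\theta)\dot r=0$. Hence $\dot r$ is proportional to $r$, and the direction of $r$ is constant. The same argument applies to $\ell$. The law of $\sigma_0$ is $\ell(\sigma)r(\sigma)$, which does not depend on $\theta$.

For \eqref{eq:Jprime}, change the parameter from $\theta$ to $\theta'$ in the single row $y$, and divide the weight of this row by $\lambda_{\theta'}$. Since the eigenvectors are unchanged, \eqref{eq:measure} still defines a probability measure. Its density with respect to $\P_\theta$ has derivative $\mathtt E_y-\E_\theta[\mathtt E_y]$ at $\theta'=\theta$.

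The variable $s$ depends only on row $-1$. So its mean under the new measure is $J(\theta')$ if $y=-1$, and $J(\theta)$ if $y=0$. Differentiating, we find
\[
\Cov_\theta(s,\mathtt E_{-1})=J'(\theta),\qquad \Cov_\theta(s,\mathtt E_0)=0 .
\]
Since $\mathtt E_0$ and $\mathtt E_{-1}$ have the same mean, \eqref{eq:Jprime} follows.
\end{proof}

In the next two proofs we use three standard facts about $\lambda$. It lies between the smallest and the largest row sum of $T$. The function $L^{-1}\log\lambda$ is analytic and convex in each of $\log a$, $\log b$ and $H$. Its derivatives in these variables are the probability that a vertex has type $a$, the probability that it has type $b$, and $\rho_2$.

\begin{proof}[Proof of Proposition~\ref{prop:ends}]
The difference $h(1,1)-h(0,0)$ has mean $\rho_1+J(\theta)$. It equals $\pm2$ at a vertex of type $a$, and $0$ otherwise. Hence
\[
|J(\theta)+\rho_1|\le2\,\P_\theta[\text{the vertex $(0,0)$ has type }a].
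\]
Take $\theta$ so small that $a<1$ and $b\ge1/2$. Let $F(\alpha)$ be $L^{-1}\log\lambda$ for the weights $(\alpha,b,1)$.

A given line can be followed by at most $2^L$ lines, and all weights are at most $2$. So $F(1)\le\log4+H_0$. On the other hand, any line can be followed by its translate $h(x,1)=h(x-1,0)$, which creates no vertex of type $a$. So $F(a)\ge-\log2-H_0$. By convexity in $\log\alpha$,
\[
\P_\theta[\text{the vertex $(0,0)$ has type }a]\le\frac{F(1)-F(a)}{\log(1/a)}\le\frac{\log8+2H_0}{\log(1/a)} .
\]
The right side tends to zero as $\theta\to0$, which proves the first inequality.

The second is proved in the same way, with $a$ and $b$ exchanged. We use the difference $h(0,1)-h(1,0)$, which has mean $J(\theta)-\rho_1$, and the translate $h(x,1)=h(x+1,0)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:field}]
Let $F(H)=L^{-1}\log\lambda$, so that $\rho_2=F'(H)\in(-1,1)$. We have $F(0)\le\log(2\max(a,b,c))$. Using the two lines $h(\cdot,1)=h(\cdot,0)\pm1$, we get $F(H)\ge|H|+\log\min(a,b)$. By convexity, for $H>0$,
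\[
F'(H)\ge\frac{F(H)-F(0)}{H}\ge1-\frac CH ,
\]
and similarly $F'(H)\le-1+C/|H|$ for $H<0$. This gives the bound on $H$, and shows that $F'$ tends to $\pm1$ as $H\to\pm\infty$. Since $F'$ is analytic, non-decreasing and not constant, it is strictly increasing.
\end{proof}

\section{Proof of Proposition~\ref{prop:conc}}\label{sec:conc}

By Proposition~\ref{prop:commute}, it is enough to prove the proposition for one value of $\theta$. We take the point of the curve \eqref{eq:curve} where
\[
a=b=(2-2\Delta)^{-1/2}.
\]
Here $a\le1$, because $\Delta\le1/2$.

We work on the finite cylinder formed by lines $-Y,\dots,Y$ and let $Y\to\infty$ at the end. The weight of a height function on this cylinder is
\[
\mathtt w(h)=e^{H\sum_x(h(x,Y)-h(x,-Y))}\prod_{\{z,z'\}}a^{|h(z)-h(z')|/2},
\]
where the product is over the two diagonals $\{z,z'\}$ of every vertex. It is unchanged when $2$ is added to $h$. The pointwise maximum and minimum of two height functions are height functions. Since $a\le1$ and the absolute value is convex,
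\[
\mathtt w(h\vee h')\,\mathtt w(h\wedge h')\ge\mathtt w(h)\,\mathtt w(h').
\]
The four functions theorem of Ahlswede and Daykin~\cite{AD} then states that, for finite sets $A$ and $A'$ of height functions,
\begin{equation}\label{eq:AD}
\mathtt w(A)\,\mathtt w(A')\le\mathtt w(A\vee A')\,\mathtt w(A\wedge A').
\end{equation}
Here $\mathtt w(A)$ is the total weight of $A$, the set $A\vee A'$ is $\{h\vee h':h\in A,\,h'\in A'\}$, and $A\wedge A'$ is defined likewise.

One consequence is monotonicity in the boundary values. Let $\zeta\le\zeta'$ be two admissible choices of heights on a non-empty set of faces, and let $D$ be an increasing event. Apply \eqref{eq:AD} to the functions in $D$ which extend $\zeta$ and the functions outside $D$ which extend $\zeta'$. This shows that $D$ is at least as likely given $\zeta'$ as given $\zeta$.

\begin{proof}[Proof of \eqref{eq:azuma}]
Normalize $h(0,0)=0$, and reveal $h(1,0),\dots,h(n,0)$ in turn. Given the heights $\zeta$ already revealed, the next one takes one of at most two values $v-1$ and $v+1$. By monotonicity and shift invariance,
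\begin{align*}
\E[h(n,0)\mid\zeta,v-1]&\le\E[h(n,0)\mid\zeta,v+1]\\
&\le\E[h(n,0)\mid\zeta+2,v+1]=\E[h(n,0)\mid\zeta,v-1]+2 .
\end{align*}
So each increment of the martingale of conditional expectations of $X_n$ lies, given the past, in an interval of length $2$. The mean of $X_n$ is $\rho_1n$ by rotation invariance. The Azuma--Hoeffding inequality gives \eqref{eq:azuma}.
\end{proof}

\begin{proof}[Proof of \eqref{eq:anti}]
Let $p_j=\P[X_n=j]$. Apply \eqref{eq:AD} with
\[
A=\{h(0,0)=0,\ h(n,0)=j-2\},\qquad A'=\{h(0,0)=-2,\ h(n,0)=j\}.
\]
We have $X_n=j$ on both $A\vee A'$ and $A\wedge A'$, so $p_{j-2}\,p_{j+2}\le p_j^2$. This inequality persists as $Y\to\infty$. The support of $p$ is an interval of $n+2\Z$, because $\ell$ and $r$ are positive. Thus $p$ is log-concave on $n+2\Z$.

Let $p_{j_0}=P$ be its maximum, and let $d=\lceil2/P\rceil$. The $p_j$ decrease away from $j_0$ and sum to one, so $p_{j_0\pm2d}\le1/d\le P/2$. By log-concavity, $p_{j_0\pm2i}\le P\,2^{-i/d}$ for $i\ge d$. Hence
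\[
\Var(X_n)\le\E[(X_n-j_0)^2]\le4d^2+8P\sum_{i\ge d}i^22^{-i/d}\le\frac C{P^2}.\qedhere
\]
\end{proof}

\section{Proof of Proposition~\ref{prop:bog}}\label{sec:bog}

In this section all expectations are under $\P_\theta$, and the constants $C,c_1>0$ depend only on $\Delta$, $\eta$ and $\theta_0$. We first show that $\varphi$ has conditional mean zero. We deduce that its averages against slowly varying functions are small, and then compute their correlation with $X_n$.

If $k(x,y)>n$, then $n$ consecutive increments on line $y-1$ are equal. Since $|\rho_1|\le1-\eta$, Proposition~\ref{prop:conc} gives
\begin{equation}\label{eq:tail}
\P_\theta[k(x,y)>n]\le2e^{-\eta^2n/2}\qquad\text{for all }n\ge1 .
\end{equation}
Together with \eqref{eq:phibound}, this shows that $\varphi(x,y)$ has uniformly bounded moments.

\subsection{The conditional mean}

\begin{lemma}\label{lem:meanzero}
Let $2\le k\le L-2$, and let $I$ be the set of faces $(x-k+1,y),\dots,(x,y)$ on the cylinder. If $F$ is a bounded function of the height differences between faces outside $I$, then
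\[
\E\big[\varphi(x,y)\,\one_{\{k(x,y)=k\}}\,F\big]=0 .
\]
In particular, $\E[\varphi(x,y)F]=0$ if $F$ depends only on height differences between faces which are not on line $y$.
\end{lemma}

\begin{proof}
Condition on the heights outside $I$. This determines $F$ and the event $\{k(x,y)=k\}$, which we assume to occur. Let $p=x-k$. The values $M_p$ and $M_{x+1}$ are now fixed, and the law of $M_{p+1},\dots,M_x$ is proportional to $\prod_{i=p}^xW_i(M_i,M_{i+1})$. With $u$ as in \eqref{eq:u}, the normalizing constant is $Z=(uW_x)(M_{x+1})$. We compute the conditional means of the three parts of $\varphi(x,y)$.

By the definition of $W'_x$, the conditional mean of $\eps(x,y)-\eps(x,y-1)$ is $(uW'_x)(M_{x+1})/Z$.

The conditional probability of a value $M_x$ is $u(M_x)W_x(M_x,M_{x+1})/Z$. All entries of $u$ are positive by Lemma~\ref{lem:ratio}, so the denominator in $q(x,y)$ cancels for every $M_x\in S_x$. The conditional mean of $q(x,y)$ is therefore $(uQ_xW_x)(M_{x+1})/Z$.

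For $q(x+1,y)$, let $p'=x+1-k(x+1,y)$, so that $p\le p'\le x-1$. Put $v=\delta_{M_p}W_p\cdots W_{p'-1}$, and for $i\in S_{p'}$ put $u_i=\delta_iW_{p'}\cdots W_x$. The conditional probability that $M_{p'}=i$ is $v(i)u_i(M_{x+1})/Z$. On this event,
\[
q(x+1,y)=\frac{(u_iQ_{x+1})(M_{x+1})}{u_i(M_{x+1})}.
\]
Again $u_i(M_{x+1})>0$ for every $i$ by Lemma~\ref{lem:ratio}. Since $\sum_iv(i)u_i=uW_x$, the conditional mean of $q(x+1,y)$ is $(uW_xQ_{x+1})(M_{x+1})/Z$.

Adding these, the conditional mean of $\varphi(x,y)$ is
\[
\frac1Z\,\Big(u\big(W'_x+W_xQ_{x+1}-Q_xW_x\big)\Big)(M_{x+1}),
\]
which vanishes by Lemma~\ref{lem:suth}. The last statement follows by summing over $k$.
\end{proof}

\subsection{Averages of $\varphi$}
For a finitely supported function $f$ on $\Z_L\times\Z$, let
\[
\varphi(f)=\sum_zf(z)\varphi(z),\qquad \mathcal D(f)=\sum_{z}\sum_{i=1}^2\big(f(z+e_i)-f(z)\big)^2 .
\]
By Lemma~\ref{lem:meanzero}, $\E[\varphi(f)]=0$.

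\begin{lemma}\label{lem:dirichlet}
We have $\E[\varphi(f)^2]\le C\,\mathcal D(f)$.
\end{lemma}

\begin{proof}
Let $\Gamma(z)=\E[\varphi(0)\varphi(z)]$. By translation invariance, $\Gamma(-z)=\Gamma(z)$. We claim that
\begin{equation}\label{eq:Gamma}
\Gamma(x,y)=0\ \text{ if }|y|\ge2,\qquad |\Gamma(x,y)|\le Ce^{-c_1|x|},\qquad \sum_z\Gamma(z)=0 .
\end{equation}

The first statement follows from Lemma~\ref{lem:meanzero}, since $\varphi(x,y)$ does not involve line $0$ when $|y|\ge2$.

For the second, we may assume that $|x|\ge6$. Write $z=(x,y)$, and let $D_0=\{k(0)\le|x|/3\}$ and $D_z=\{k(z)\le|x|/3\}$. The variable $\varphi(z)\one_{D_z}$ depends only on the columns between $x-|x|/3$ and $x+1$. On $D_0$, the set $I$ attached to the origin in Lemma~\ref{lem:meanzero} avoids these columns. So $\E[\varphi(0)\one_{D_0}\varphi(z)\one_{D_z}]=0$. The complement of $D_0\cap D_z$ contributes at most $Ce^{-c_1|x|}$, by \eqref{eq:phibound}, \eqref{eq:tail} and H\"older's inequality.

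For the third, the first statement and \eqref{eq:telescope} give
\[
\sum_z\Gamma(z)=\E\big[\varphi(0)\,(\mathtt E_1-\mathtt E_{-2})\big].
\]
Rows $1$ and $-2$ do not involve line $0$, so this vanishes by Lemma~\ref{lem:meanzero}.

Since $\Gamma$ is even and sums to zero,
\[
\E[\varphi(f)^2]=\sum_{z,z'}f(z)f(z')\Gamma(z'-z)=-\frac12\sum_{z'}\Gamma(z')\sum_z\big(f(z+z')-f(z)\big)^2 .
\]
For $z'=(x,y)$, the inner sum is at most $(|x|+|y|)^2\mathcal D(f)$, by the triangle inequality in $\ell^2$ along a shortest path. The lemma now follows from the first two statements in \eqref{eq:Gamma}.
\end{proof}

\subsection{The correlation with the height}

\begin{lemma}\label{lem:anomaly}
Let $A(x)=\E[\varphi(x,0)\,s]$, where $s=h(0,0)-h(0,-1)$. Then
\[
|A(x)|\le Ce^{-c_1|x|},\qquad \sum_{x\in\Z_L}A(x)=-J'(\theta),
\]
and
\begin{equation}\label{eq:corr}
\E[\varphi(f)X_n]=\sum_{x\in\Z_L}f(x,0)\big(A(x-n)-A(x)\big).
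\end{equation}
\end{lemma}

\begin{proof}
If $k(x,0)\le|x|$, then the set $I$ in Lemma~\ref{lem:meanzero} does not contain the face $(0,0)$. Hence $A(x)=\E[\varphi(x,0)\,s\,\one_{\{k(x,0)>|x|\}}]$, and the bound follows from \eqref{eq:phibound} and \eqref{eq:tail}. The value of the sum follows from \eqref{eq:telescope} and \eqref{eq:Jprime}.

The variable $X_n$ depends only on line $0$, so $\E[\varphi(x,y)X_n]=0$ for $y\ne0$ by Lemma~\ref{lem:meanzero}. For $y=0$, write
\[
X_n=\big(h(n,0)-h(n,-1)\big)+\big(h(n,-1)-h(0,-1)\big)-s .
\]
The middle term does not involve line $0$, so it is orthogonal to $\varphi(x,0)$. The first term is a translate of $s$. Hence $\E[\varphi(x,0)X_n]=A(x-n)-A(x)$, which gives \eqref{eq:corr}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:bog}]
Let $|z|$ be the Euclidean distance from $z$ to the origin on the cylinder, and take
\[
f(z)=\begin{cases}
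1&\text{if }|z|\le\sqrt n,\\[2pt]
\dfrac{\log(n/(2|z|))}{\log(\sqrt n/2)}&\text{if }\sqrt n\le|z|\le n/2,\\[6pt]
0&\text{if }|z|\ge n/2 .
\end{cases}
\]
The gradient of $f$ is at most $C/(|z|\log n)$ near the annulus $\sqrt n\le|z|\le n/2$ and vanishes elsewhere. So $\mathcal D(f)\le C/\log n$.

We have $f(x,0)=1$ for $|x|\le\sqrt n$. Since $n\le L/2$, we also have $f(x,0)=0$ for $|x-n|\le n/2$. Lemma~\ref{lem:anomaly} therefore gives
\[
\big|\E[\varphi(f)X_n]-J'(\theta)\big|\le Ce^{-c_1\sqrt n}.
\]
On the other hand, $\varphi(f)$ has mean zero. By the Cauchy--Schwarz inequality and Lemma~\ref{lem:dirichlet},
\[
\big|\E[\varphi(f)X_n]\big|^2\le\E[\varphi(f)^2]\,\Var_\theta(X_n)\le\frac{C\Var_\theta(X_n)}{\log n}.
\]
Combining the last two estimates proves \eqref{eq:bog}.
\end{proof}

\appendix
\section{Proofs of Lemma~\ref{lem:suth} and Lemma~\ref{lem:ratio}}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:suth}]
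The map $h\mapsto-h$ preserves the types of the vertices and the matrices $Q_x$. Also, $U_x-B_x$ changes by at most $2$ from one column to the next. So there are four cases to check. At a free column we order $S_x$ as $(B_x+1,B_x-1)$, and we write $Q$ for the matrix $Q_x$ there. We list the types of the two vertices as (lower, upper), and recall that $c=1$.

\emph{Case 1: both columns are free and $\beta_x=1$.} The two diagonal entries have types $(a,b)$ and $(b,a)$. The upper right entry has types $(c,c)$. The lower left entry is excluded, since $M$ would jump by $3$. Using $\dot ab-a\dot b=1$, we get
\[
W_x=\begin{pmatrix}ab&1\\0&ab\end{pmatrix},\qquad W'_x=\begin{pmatrix}-1&0\\0&1\end{pmatrix}.
\]
The diagonal part of $Q$ commutes with $W_x$, so
\[
QW_x-W_xQ=\begin{pmatrix}0&ab\\ab&1\end{pmatrix}-\begin{pmatrix}1&ab\\ab&0\end{pmatrix}=W'_x .
\]

\emph{Case 2: $x$ is free and $U_{x+1}=B_{x+1}+2$.} The two entries have types $(b,c)$ and $(c,a)$. By \eqref{eq:ode},
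\[
W_x=\begin{pmatrix}b\\a\end{pmatrix},\qquad W'_x=\begin{pmatrix}-\dot b\\ \dot a\end{pmatrix}=\begin{pmatrix}a-\Delta b\\b-\Delta a\end{pmatrix}=QW_x ,
\]
and $Q_{x+1}=0$.

\emph{Case 3: $U_x=B_x+2$ and $x+1$ is free.} The two entries have types $(a,c)$ and $(c,b)$. By \eqref{eq:ode},
\[
W_x=\begin{pmatrix}a&b\end{pmatrix},\qquad W'_x=\begin{pmatrix}-\dot a&\dot b\end{pmatrix}=\begin{pmatrix}\Delta a-b&\Delta b-a\end{pmatrix}=-W_xQ ,
\]
and $Q_x=0$.

\emph{Case 4: $U=B+2$ in both columns.} The two vertices have the same type, so $W_x>0$ and $W'_x=0$. Also $Q_x=Q_{x+1}=0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:ratio}]
Every row of every matrix $W_i$ above has a positive entry, so $u\ne0$. This proves the lemma if $x$ is not free.

Suppose that $x$ is free. By the symmetry $h\mapsto-h$, we may assume that $\beta_p=-1$ and $\beta_{p+1}=\dots=\beta_{x-1}=1$. For a free column $i\in(p,x]$, let $(u_+,u_-)$ be the entries of $\delta_{M_p}W_p\cdots W_{i-1}$ at $B_i+1$ and $B_i-1$, and let $R_i=u_-/u_+$. If $i>p$, both $i$ and $i+1\le x$ are free, and $u_+>0$ at $i$, then Case~1 shows that $u_+>0$ at $i+1$ and
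\begin{equation}\label{eq:R}
R_{i+1}=R_i+\frac1{ab}.
\end{equation}

Assume first that all the columns $p,\dots,x$ are free. By Case~1 and symmetry, the rows of $W_p$ are $(ab,0)$ and $(1,ab)$. So $u_+>0$ at $p+1$, and $R_{p+1}\in\{0,ab\}$. Applying \eqref{eq:R} $k-1\ge1$ times gives
\[
\frac1{ab}\le R_x\le ab+\frac k{ab}.
\]
Otherwise, let $i\in[p,x)$ be the last column which is not free. By Case~3 and symmetry, both entries at $i+1$ are positive and $R_{i+1}\in\{a/b,b/a\}$. Applying \eqref{eq:R} at most $k$ times gives
\[
\min\Big(\frac ab,\frac ba\Big)\le R_x\le\max\Big(\frac ab,\frac ba\Big)+\frac k{ab}.
\]
In both cases the two entries of $u$ are positive and, since $a,b\le2$, both $R_x$ and $1/R_x$ are at most $Ck$.
\end{proof}

\end{document}
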